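\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\large Exact Landau levels in non-constant magnetic fields:\\ a solution of the Iwatsuka problem}\\[3mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study two dimensional Schr\"odinger operators whose magnetic field depends on one coordinate only. A conjecture which goes back to Iwatsuka's work of 1985 predicts that the spectrum is purely absolutely continuous whenever the field is not constant. We decide exactly when this is true, for all non-negative fields and for all fields whose primitive tends to infinity in modulus. Only local integrability is assumed.

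First, we prove a rigidity theorem: an eigenvalue exists if and only if the field is real analytic and solves one of an explicit sequence of ordinary differential equations. Hence the conjecture holds outside a countable union of finite dimensional families.

Second, we identify the non-negative exceptions with the trajectories of a Toda-type chain. Exceptions occur at every excited Landau level and arbitrarily close to a constant field, so the conjecture as stated is false. If the field changes sign, even the bottom of the spectrum can be an eigenvalue.
\end{abstract}

\section{Introduction}

This paper is about what remains of the Landau levels when the magnetic field is not constant. Cornean, Helffer and Purice \cite{CHP} proved that, in a weak field varying slowly around a positive mean, the bottom of the spectrum of a periodic Schr\"odinger operator consists of narrow islands separated by gaps. They bounded the width of these islands from above. We study the opposite question: must a non-constant field broaden the levels, or can one of them remain an exact eigenvalue?

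The basic case is that of a field which depends on one coordinate. Iwatsuka \cite{Iw} showed that many such fields turn all Landau levels into absolutely continuous spectrum. The statement that \emph{every} non-constant one does so is known as the Iwatsuka conjecture; see \cite[Section 6.5]{CFKS} and \cite{EK,Tu}. We determine all the fields for which it fails, in a class much larger than the one considered in \cite{Iw}.

\subsection{Preliminaries}

Let $B\in L^1_{\rm loc}(\R)$ be real, and let $V\in L^\infty_{\rm loc}(\R)$ be real and bounded from below. Functions which agree almost everywhere are identified. We put
$$
A(x):=\int_0^xB(t)\,dt\,,\qquad W(x):=\int_0^xA(t)\,dt\,,
$$
and define in $L^2(\R^2)$, by means of its quadratic form, the operator
\begin{equation}\label{H}
H_{B,V}:=-\partial_x^2+\big(-i\partial_y-A(x)\big)^2+V(x)\,,\qquad H_B:=H_{B,0}\,.
\end{equation}
The Fourier transform in $y$ turns it into the direct integral over $k\in\R$ of
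$$
h(k):=-\frac{d^2}{dx^2}+(k-A)^2+V\quad\text{in }L^2(\R)\,.
$$
We work under at least one of the following assumptions.

\begin{hypothesis}\label{Hpos}
{\it The field is non-negative: $B\geq0$.}
\end{hypothesis}

\begin{hypothesis}\label{Hconf}
{\it The field is confining: $A(x)\to\pm\infty$ as $x\to\pm\infty$.}
\end{hypothesis}

Under Hypothesis \ref{Hconf} the following facts are standard (see \cite[Chapter VII]{Ka} and \cite[Section XIII.16]{RS}).

\smallskip
\noindent 1. The operator $h(k)$ has compact resolvent and simple eigenvalues $\lambda_0(k)<\lambda_1(k)<\cdots$. The eigenfunction of $\lambda_n(k)$ has exactly $n$ zeros.

\noindent 2. Each band function $\lambda_n$ is real analytic on $\R$.

\noindent 3. $H_{B,V}$ has no singular continuous spectrum. A number $E$ is an eigenvalue of $H_{B,V}$ if and only if some band is \emph{flat}, $\lambda_n\equiv E$. Its multiplicity is then infinite.

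\begin{remark}
Hypothesis \ref{Hconf} takes care of all fields with $|A(x)|\to\infty$ as $|x|\to\infty$. Indeed, the reflection $y\mapsto-y$ changes the sign of $A$. If $A$ has the same infinite limit at both ends, then $\lambda_0(k)\to\infty$ in one direction and no band is flat.
\end{remark}

\subsection{The main results}

\begin{definition}
Let $B$ and $V$ be real analytic and $E\in\R$. The \emph{Laplace sequence} of $(B,V,E)$ consists of the meromorphic functions
\begin{equation}\label{Laplace}
U_{-1}:=E+B-V,\qquad U_0:=E-B-V,\qquad U_{j+1}:=2U_j-U_{j-1}+\big(U_j'/U_j\big)'\quad(j\geq0),
\end{equation}
the recursion being continued as long as $U_j\not\equiv0$. It \emph{terminates} if $U_n\equiv0$ for some $n\geq0$.
\end{definition}

For a constant field $b$ and $V=0$ we have $U_j=E-(2j+1)b$, so the sequence terminates exactly at the Landau levels. Our first result says that this is the only mechanism which produces eigenvalues.

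\begin{theorem}\label{mainTh}
Assume Hypothesis \ref{Hpos} or Hypothesis \ref{Hconf}. Then $H_B$ has no singular continuous spectrum, and for $E\in\R$ the following are equivalent:
\begin{enumerate}
\item[(a)] $E$ is an eigenvalue of $H_B$;
\item[(b)] $B$ is confining and real analytic, and the Laplace sequence of $(B,0,E)$ terminates.
\end{enumerate}
\end{theorem}

The non-negative exceptional fields can be listed completely. Fix $n\geq1$ and $b>0$. Let $C$ be the tridiagonal $n\times n$ matrix, indexed by $0,\dots,n-1$, with
$$
C_{00}=3,\qquad C_{jj}=2\ \ (j\geq1),\qquad C_{j,j+1}=C_{j+1,j}=-1\,.
$$
For $u:\R\to\R^n$ we consider the Toda-type chain
\begin{equation}\label{Toda}
u''=-C\big(e^u-\overline U\big)\,,\qquad (e^u)_j:=e^{u_j},\qquad \overline U_j:=2(n-j)b\,.
\end{equation}
Its only equilibrium is given by $e^u=\overline U$.

\begin{theorem}\label{TodaTh}
\begin{enumerate}
\item Every solution $u$ of \eqref{Toda} is global and bounded. The field
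\begin{equation}\label{Bu}
B_u:=(2n+1)b-e^{u_0}
\end{equation}
is real analytic, $A(x)-bx$ is bounded, and $H_{B_u}$ has the flat band $\lambda_n\equiv(2n+1)b$. Different solutions give different fields, and $B_u$ is constant only at the equilibrium. If the initial data are close to the equilibrium, then $B_u$ is uniformly close to $b$.
\item Conversely, assume either Hypothesis \ref{Hpos}, or Hypothesis \ref{Hconf} with $B\geq0$ on some half-line. If $B$ is not constant and $E$ is an eigenvalue of $H_B$, then $E=(2n+1)b$ and $B=B_u$ for some $n\geq1$, some $b>0$ and some solution $u$ of \eqref{Toda}.
\end{enumerate}
\end{theorem}

\begin{remark}\label{explicit}
The case $n=1$ disproves the Iwatsuka conjecture and can be checked by hand. Take a small oscillation $u$ of the scalar equation $u''=6b-3e^u$. Then $B=3b-e^u$ is positive, periodic and not constant, and for every $k\in\R$
$$
\psi(x)=\Big(k-A(x)+\tfrac12u'(x)\Big)\,e^{kx-W(x)}
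$$
is a square integrable solution of $h(k)\psi=3b\,\psi$.
\end{remark}

Apart from these exceptions the conjecture is true. In particular we get the following.

\begin{corollary}\label{cor}
Let $B$ be non-constant and satisfy Hypothesis \ref{Hpos} or Hypothesis \ref{Hconf}.
\begin{enumerate}
\item If $B$ is not real analytic, the spectrum of $H_B$ is purely absolutely continuous.
\end{enumerate}
Assume in addition that $B\geq0$ on some half-line.
\begin{enumerate}
\item[2.] The spectrum of $H_B$ is purely absolutely continuous if $B$ has a limit at $+\infty$ or at $-\infty$, if $B$ is unbounded, or if $A(x)-bx$ is unbounded for every $b$.
\item[3.] If $B$ is confining, the lowest band of $H_B$ is not flat, and for each $n$ there are only finitely many $g>0$ for which the $n$-th band of $H_{gB}$ is flat.
\item[4.] The spectrum of $H_{gB}$ is purely absolutely continuous for all $g>0$ outside a countable set.
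\end{enumerate}
\end{corollary}

\begin{remark}
Consider the slowly varying fields $\epsilon B_0+\kappa\epsilon B(\epsilon x)$ of \cite{CHP}, with $V=0$, a non-constant profile $B$ of one variable, and $0<\kappa\|B\|_\infty<B_0$. A dilation turns them into $\epsilon^{-1}(B_0+\kappa B(x))$. So for every such profile the spectrum is purely absolutely continuous \emph{at all energies}, except for countably many $\epsilon$.
\end{remark}

The sign condition cannot be dropped from the statement about the lowest band.

\begin{theorem}\label{groundTh}
There exist periodic real analytic fields $B$, changing sign and with mean value $b>0$, such that $\lambda_0\equiv5b$. For these fields the bottom of the spectrum of $H_B$ is an eigenvalue of infinite multiplicity.
\end{theorem}

The method also settles the electric version of the problem.

\begin{theorem}\label{elecTh}
Assume Hypothesis \ref{Hconf}.
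\begin{enumerate}
\item Suppose that one of the functions $B$, $V$ is real analytic. Then $E$ is an eigenvalue of $H_{B,V}$ if and only if both are real analytic and the Laplace sequence of $(B,V,E)$ terminates.
\item Let $B\equiv b>0$ and let $V$ be non-constant. Then $E$ is an eigenvalue of $H_{b,V}$ if and only if $V=E-b-e^{u_0}$, where $u$ solves \eqref{Toda} for some $n\geq1$, with $C_{00}=3$ replaced by $C_{00}=1$. In that case $\lambda_n\equiv E$, and $V$ has mean value $E-(2n+1)b$.
\end{enumerate}
\end{theorem}

\begin{remark}
Two situations are not covered. One is that of sign-changing fields for which $|A|$ does not tend to infinity. The other is that of potentials depending on both variables, such as the general crystal potentials of \cite{CHP}.
\end{remark}

\subsection{Comments on the state of the art}

After \cite{Iw}, further sufficient conditions for absolute continuity were found by M\u antoiu and Purice \cite{MP}, Exner and Kova\v r\'\i k \cite{EK} and Tu\v sek \cite{Tu}, and for random fields by Leschke, Warzel and Weichlein \cite{LWW}. As far as we know, the conjecture was open even for general compactly supported perturbations of a constant field. That case is contained in the first point of Corollary \ref{cor}.

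The implication (b)$\Rightarrow$(a) of Theorem \ref{mainTh} rests on a known idea. The cascade method of Laplace was applied to magnetic Schr\"odinger operators by Novikov and Veselov \cite{NV}. They used it to produce exactly solvable levels from the degenerate ground state of the Pauli operator \cite{AC,DN}, and they exploited its relation with the Toda lattice. For a constant field, Danilov \cite{Da} constructed periodic electric potentials which preserve a prescribed excited Landau level. We also recall that, to first order in a weak periodic modulation of the field, the width of a band vanishes for special periods \cite{PV}.

The main new point is the converse implication (a)$\Rightarrow$(b), which is obtained without periodicity, regularity, smallness or asymptotic assumptions. It borrows two classical ideas. One is Thomas' continuation to complex momenta \cite{Th}. The other is the use of solutions of the form ``exponential times polynomial'', familiar from reflectionless potentials.

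\subsection{Outline of the proof}

\noindent{\bf Step 1: The Weyl function of a flat band is rational, see Subsections \ref{SScomplex} and \ref{SSweyl}.} We fix the energy and regard the Weyl function as a function of the momentum $k$. Green's formula controls the sign of its imaginary part when $\re k$ is large and positive if we integrate from $-\infty$, and when $\re k$ is large and negative if we integrate from $+\infty$. On a flat band the left and right Weyl functions coincide, so both pieces of information apply to one meromorphic function. This forces it to be rational.

\medskip
\noindent{\bf Step 2: The eigenfunctions are polynomials in the momentum, see Subsections \ref{SSpoly} and \ref{SSconv}.} Hadamard's theorem shows that the eigenfunctions equal $e^{kx-W(x)}$ times a monic polynomial in $k$. Conversely, any solution of this form is square integrable.

\medskip
\noindent{\bf Step 3: Analysis of the polynomial solutions, see Section \ref{Stoda}.} The coefficients of the polynomial and the function $A$ solve a closed system of differential equations. The Euclidean algorithm turns this system into the Laplace sequence. For non-negative fields all terms of the sequence are positive, which gives \eqref{Toda}.

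\medskip
Non-negative fields which are not confining are treated in Appendix \ref{Afinite}. An elementary estimate for large momenta is proved in Appendix \ref{AWKB}.

\section{Earlier results on flat bands}

For comparison we state the two results closest to ours. They are not used in the proofs.

\begin{theorem}[Iwatsuka \cite{Iw}]
Let $B$ be smooth with $0<\inf B\leq\sup B<\infty$, and suppose that $\limsup_{x\to-\infty}B(x)<\liminf_{x\to+\infty}B(x)$. Then $H_B$ has purely absolutely continuous spectrum.
\end{theorem}

The proof compares the values of $\lambda_n(k)$ for $k\to-\infty$ and $k\to+\infty$. Such a comparison gives no information for an oscillating field, and Remark \ref{explicit} shows that the conclusion can then fail.

\begin{theorem}[Danilov \cite{Da}]
For every $b>0$ and $n\geq1$ there are non-constant smooth periodic potentials of mean zero such that $(2n+1)b$ is an eigenvalue of the perturbed Landau Hamiltonian with field $b$.
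\end{theorem}

Theorem \ref{elecTh} gives all the potentials of one variable, periodic or not, which have an eigenvalue. For generic doubly periodic potentials and rational flux there are no eigenvalues, by a theorem of Klopp \cite{Kl}.

\section{The eigenfunctions of a flat band}\label{Sflat}

Throughout this section we assume Hypothesis \ref{Hconf}. Adding the same constant to $V$ and $E$, we may suppose that $V\geq0$. Primes denote derivatives in $x$. We call $x_0$ a \emph{crossing point} if
$$
A(x)\leq A(x_0)\leq A(\tilde x)\quad\text{whenever } x\leq x_0\leq\tilde x\,.
$$
Crossing points exist if $B\geq0$ on a half-line: every point far enough along this half-line is one.

The function $\psi=e^{kx-W}f$ solves
\begin{equation}\label{ode}
-\psi''+\big((k-A)^2+V-E\big)\psi=0
\end{equation}
if and only if
\begin{equation}\label{eqf}
f''+2(k-A)f'+(E-B-V)f=0\,.
\end{equation}
The following is our key result.

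\begin{proposition}\label{mainP}
The number $E$ is an eigenvalue of $H_{B,V}$ if and only if, for some $n\geq0$, there is a monic polynomial
\begin{equation}\label{poly}
f(x,k)=k^n+a_1(x)k^{n-1}+\dots+a_n(x)\,,\qquad a_j\in W^{2,1}_{\rm loc}(\R;\R),
\end{equation}
which solves \eqref{eqf} for all $k$. In that case $f$ can be chosen so that at every crossing point $x_0$
\begin{equation}\label{herg}
-\frac{f'(x_0,k)}{f(x_0,k)}=\sum_{i=1}^n\frac{r_i}{k-k_i}\,,\qquad r_i>0,\quad k_1<\dots<k_n\,.
\end{equation}
\end{proposition}

In Subsections \ref{SScomplex}--\ref{SSpoly} we assume that $E$ is an eigenvalue of $H_{B,V}$. Then $E>0$, and $E$ is an eigenvalue of $h(k)$ for all real $k$.

\subsection{Complex momenta}\label{SScomplex}

Let $\mathcal Q:=\{\psi\in H^1(\R)\,:\,A\psi\in L^2,\ V^{1/2}\psi\in L^2\}$ be the common form domain of the operators $h(k)$. It is compactly embedded in $L^2(\R)$.

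\begin{lemma}\label{Lholo}
For every $k\in\C$ the solutions of \eqref{ode} in $\mathcal Q$ form a one dimensional space. Locally in $k$ it has a generator $\psi_k$ such that $\psi_k(x)$ and $\psi_k'(x)$ are holomorphic in $k$ for each $x$.
\end{lemma}

\begin{proof}
The map $h(0)+1:\mathcal Q\to\mathcal Q^*$ is an isomorphism. Multiplication by $k^2-2kA-E-1$ is bounded from $\mathcal Q$ to $L^2$, hence compact from $\mathcal Q$ to $\mathcal Q^*$. So $h(k)-E$ is an entire family of Fredholm operators of index zero. It is not invertible for real $k$. By the analytic Fredholm theorem it has a kernel for every $k\in\C$. The Wronskian of two solutions in $H^1$ is constant and integrable, so the kernel has dimension one.

Fix $k_0$. Choose $\chi\in\mathcal Q^*$ outside the range of $h(k_0)-E$, and a continuous linear form $\ell$ on $\mathcal Q$ which does not vanish on its kernel. The map
$$
(\psi,c)\mapsto\big((h(k)-E)\psi+c\chi,\ \ell(\psi)\big)
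$$
is invertible at $k=k_0$, hence for nearby $k$. Injectivity shows that $\ell$ does not vanish on the kernel of $h(k)-E$. The preimage of $(0,1)$ is therefore of the form $(\psi_k,0)$, and it is holomorphic in $k$ with values in $\mathcal Q\times\C$. This gives the claim for $\psi_k(x)$, and the claim for $\psi_k'(x)$ follows by integrating \eqref{ode} twice.
\end{proof}

\subsection{The Weyl function}\label{SSweyl}

We define
$$
m(x,k):=\frac{\psi_k'(x)}{\psi_k(x)}\in\C\cup\{\infty\}\,.
$$
This does not depend on the choice of $\psi_k$, and $m(x,\bar k)=\overline{m(x,k)}$.

\begin{lemma}\label{Lsign}
For each $x$ there is $R>0$ such that, for $|k|\geq R$, we have $\psi_k(x)\neq0$, and $\im m(x,k)>0$ if $\im k>0$. If $x$ is a crossing point, then $\im m(x,k)>0$ in the whole upper half-plane.
\end{lemma}

\begin{proof}
Write $k=\sigma+i\tau$ and $\psi=\psi_k$, and put
$$
a^+(x):=\sup_{t\leq x}A(t)\,,\qquad a^-(x):=\inf_{t\geq x}A(t)\,.
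$$
The function $\psi'\overline\psi$ is integrable and has the integrable derivative $|\psi'|^2+((k-A)^2+V-E)|\psi|^2$. So it tends to zero at \emph{both} ends of the line, and
\begin{equation}\label{green}
\psi'(x)\overline{\psi(x)}=\int_{-\infty}^x\Big(|\psi'|^2+\big((k-A)^2+V-E\big)|\psi|^2\Big)
=-\int_x^{\infty}\Big(|\psi'|^2+\big((k-A)^2+V-E\big)|\psi|^2\Big)\,.
\end{equation}
If $k$ is real, and $k\geq a^+(x)+\sqrt E$ or $k\leq a^-(x)-\sqrt E$, one of the two integrals is positive. Hence $\psi(x)\neq0$.

Let now $\tau>0$. The imaginary part of \eqref{green} reads
$$
J(x):=\im\big(\psi'(x)\overline{\psi(x)}\big)=2\tau\int_{-\infty}^x(\sigma-A)|\psi|^2=2\tau\int_x^\infty(A-\sigma)|\psi|^2\,.
$$
Since $\psi$ has isolated zeros, we obtain
\begin{equation}\label{Jpos}
J(x)>0\quad\text{if }\ \sigma\geq a^+(x)\ \text{ or }\ \sigma\leq a^-(x)\,.
\end{equation}
The inequality $J(x)>0$ means that $\psi(x)\neq0$ and $\im m(x,k)>0$. At a crossing point $a^+(x)=a^-(x)$, so the last assertion of the lemma is proved.

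It remains to show that $J(x)>0$ when $a^-(x)\leq\sigma\leq a^+(x)$ and $\tau$ is large. Fix $X<x$ so negative that
$$
a^+(X)\leq a^-(x)\qquad\text{and}\qquad\int_X^x\big(a^-(x)-A\big)\geq1\,.
$$
On $[X,x]$ write $\psi=\alpha+\beta$ and $\psi'=(k-A)(\alpha-\beta)$. Then
\begin{equation}\label{Jab}
J=\tau\big(|\alpha|^2-|\beta|^2\big)+2(\sigma-A)\im(\alpha\overline\beta)\,.
\end{equation}
By \eqref{Jpos} we have $J(X)>0$, so $|\beta(X)|\leq2|\alpha(X)|$ for large $\tau$. Let $S:=\int_X^x(k-A)$. Its real part is bounded and at least $1$. Lemma \ref{LWKB} gives, uniformly in $\sigma$,
$$
\alpha(x)=e^S\alpha(X)+\mathcal O(\tau^{-1})|\alpha(X)|\,,\qquad
\beta(x)=e^{-S}\beta(X)+\mathcal O(\tau^{-1})|\alpha(X)|\,.
$$
Since $2e^{-2}<1/2$, we get $|\beta(x)|\leq|\alpha(x)|/2$ for large $\tau$. Then $J(x)>0$ by \eqref{Jab}. The case $\tau<0$ follows by complex conjugation.
\end{proof}

\begin{lemma}\label{Lrat}
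For each $x$ the function $m(x,\cdot)$ is rational, and $m(x,k)=c_1k+\mathcal O(1)$ as $k\to\infty$, with $c_1=c_1(x)\geq0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{Lholo} and \ref{Lsign}, $m(x,\cdot)$ is meromorphic in $\C$ and has no poles for $|k|\geq R$. Its Laurent expansion $\sum_{j\in\mathbb Z}c_jk^j$ in that region has real coefficients. For $\rho>R$ and $0\leq\theta\leq\pi$ we have
$$
0\leq\im m(x,\rho e^{i\theta})=\sum_{j\geq1}\big(c_j\rho^j-c_{-j}\rho^{-j}\big)\sin j\theta\,.
$$
We integrate against $j\sin\theta\pm\sin j\theta\geq0$ and obtain
$$
\big|c_j\rho^j-c_{-j}\rho^{-j}\big|\leq j\,\big(c_1\rho-c_{-1}\rho^{-1}\big)\,.
$$
Letting $\rho\to\infty$ gives $c_1\geq0$ and $c_j=0$ for $j\geq2$. So $m(x,\cdot)$ is meromorphic on the Riemann sphere.
\end{proof}

\subsection{Construction of the polynomial}\label{SSpoly}

Write $m(0,k)=Q(k)/P(k)$ with coprime real polynomials, $P$ being monic of degree $n$. Let $\psi(x,k)$ be the solution of \eqref{ode} with
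$$
\psi(0,k)=P(k)\,,\qquad\psi'(0,k)=Q(k)\,.
$$
For every $k\in\C$ it is a non-zero multiple of $\psi_k$. For fixed $x$ it is an entire function of $k$. It has exponential type by Lemma \ref{LWKB}, and finitely many zeros by Lemma \ref{Lsign}. Hadamard's theorem shows that
\begin{equation}\label{had}
\psi(x,k)=e^{\gamma(x)k}\,p(x,k)\,,
\end{equation}
with $p(x,\cdot)$ a polynomial.

To identify the two factors we use Lemma \ref{LWKB} again. With $c_1=c_1(0)$, the initial data satisfy
$$
\alpha(0)=\tfrac12(1+c_1)k^n+\mathcal O(|k|^{n-1})\,,\qquad\beta(0)=\mathcal O(|k|^n)\,.
$$
Let $k\to+\infty$ if $x>0$, and $k\to-\infty$ if $x<0$. In both cases
$$
\psi(x,k)=\tfrac12(1+c_1)\,k^n\,e^{kx-W(x)}\big(1+\mathcal O(|k|^{-1})\big)\,.
$$
Comparison with \eqref{had} gives $\gamma(x)=x$. It also shows that, for $x\neq0$,
$$
f(x,k):=e^{-kx+W(x)}\psi(x,k)
$$
is a polynomial in $k$ of degree $n$ with leading coefficient $\frac12(1+c_1)$. At $x=0$ it equals $P$. By Lagrange interpolation the coefficients of $f$ are linear combinations of $n+1$ functions $f(\cdot,k_i)$, so they belong to $W^{2,1}_{\rm loc}$. In particular the leading coefficient is continuous, and therefore equals $1$. Thus $f$ has the form \eqref{poly} and solves \eqref{eqf}.

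The polynomials $f(x,\cdot)$ and $f'(x,\cdot)$ have no common root, because no $\psi(\cdot,k)$ vanishes identically. Hence
$$
m(x,k)=k-A(x)+\frac{f'(x,k)}{f(x,k)}
$$
has $n$ poles in $\C$, counted with multiplicity. At a crossing point this rational function maps the upper half-plane into itself. Its poles are then real and simple, with negative residues. This is \eqref{herg}.

\subsection{Polynomial solutions give eigenfunctions}\label{SSconv}

We now prove the converse part of Proposition \ref{mainP}. Let $f$ be as in \eqref{poly} and solve \eqref{eqf}, and put $\psi:=e^{kx-W}f$. Fix $k_0\in\R$ and distinct real numbers $k_1,\dots,k_{n+1}>k_0$. Lagrange interpolation gives constants $\gamma_i$ with
\begin{equation}\label{lagr}
\psi(x,k_0)=\sum_{i=1}^{n+1}\gamma_i\,e^{(k_0-k_i)x}\,\psi(x,k_i)\,.
\end{equation}
Let $q_i:=(k_i-A)^2+V-E$. On some half-line $[X,\infty)$ we have $1\leq q_i\leq q_0$ for all $i$. Let $g_+$ be the solution of $g''=q_0g$ with $g_+(X)=g_+'(X)=1$. Comparing the Volterra series term by term, we see that $\psi(x,k_i)=\mathcal O(g_+(x))$ as $x\to+\infty$. By \eqref{lagr}, $\psi(x,k_0)=o(g_+(x))$.

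Since $q_0\geq1$, the solutions of $g''=q_0g$ are spanned by $g_+$ and an exponentially decaying solution. Hence $\psi(\cdot,k_0)$ decays exponentially at $+\infty$. The same argument with $k_i<k_0$ gives the decay at $-\infty$.

The potential in $h(k_0)$ is bounded from below, so a non-zero square integrable solution is an eigenfunction. Thus $E$ is an eigenvalue of $h(k_0)$ whenever $f(0,k_0)\neq0$, that is, for all but at most $n$ values of $k_0$. So $E$ is an eigenvalue of $H_{B,V}$, and Proposition \ref{mainP} is proved. \qed

\section{The exceptional fields}\label{Stoda}

\subsection{Proof of Theorem \ref{mainTh} and of the first part of Theorem \ref{elecTh}}

By Proposition \ref{Pfinite}, a non-negative field which is not confining gives purely absolutely continuous spectrum. So we may assume Hypothesis \ref{Hconf}, and it suffices to prove the first part of Theorem \ref{elecTh}.

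\paragraph{Analyticity.} Let $E$ be an eigenvalue and let $f$ be given by Proposition \ref{mainP}. If $n=0$, then \eqref{eqf} says that $B+V=E$. If $n\geq1$, the coefficient of $k^n$ in \eqref{eqf} gives $E-B-V=-2a_1'$, so that
\begin{equation}\label{closed}
A'=E-V+2a_1'\,,\qquad f''=-2(k-A)f'+2a_1'f\,.
\end{equation}
The last expression has degree at most $n-1$ in $k$.

If $V$ is real analytic, \eqref{closed} is a first order system with analytic right hand side for the $2n+1$ unknowns $A,a_j,a_j'$. Its solutions are real analytic, and so is $B=A'$. If instead $B$ is real analytic, the second equation in \eqref{closed} shows that the $a_j$ are real analytic. Then so is $V=E-B+2a_1'$.

\paragraph{The Laplace transformation.} Assume that $B$ and $V$ are real analytic. Put $A_0:=A$ and, as long as $U_j\not\equiv0$,
$$
A_{j+1}:=A_j-\frac{U_j'}{2U_j}\,.
$$
Since $U_0=U_{-1}-2A_0'$, the recursion \eqref{Laplace} is equivalent to $U_{j+1}=U_j-2A_{j+1}'$. Let
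$$
L_jf:=f''+2(k-A_j)f'+U_jf\,,
$$
so that \eqref{eqf} reads $L_0f=0$. Consider the system
\begin{equation}\label{step}
f_j'=-\tfrac12U_j\,f_{j+1}\,,\qquad f_j=(k-A_{j+1})f_{j+1}+\tfrac12f_{j+1}'\,.
\end{equation}
Eliminating $f_{j+1}$ gives $L_jf_j=0$, and eliminating $f_j$ gives $L_{j+1}f_{j+1}=0$. So \eqref{step} is a bijection between the solutions of these two equations.

Suppose that $f_j$ is a monic polynomial in $k$ of degree $d\geq1$, with meromorphic coefficients, and that $L_jf_j=0$. The coefficient of $k^d$ in this equation shows that the coefficient of $k^{d-1}$ in $f_j'$ is $-U_j/2$. If $U_j\not\equiv0$, it follows that $f_{j+1}$ is monic of degree $d-1$. Finally, $L_j1=0$ means $U_j\equiv0$. Starting from $f_0=f$, we conclude that the Laplace sequence terminates after at most $n$ steps.

Conversely, suppose that $U_n\equiv0$. Put $f_n:=1$ and define $f_{n-1},\dots,f_0$ by the second formula in \eqref{step}. Then $f_0$ is monic of degree $n$, has meromorphic coefficients, and solves $L_0f_0=0$. This linear equation has analytic coefficients, so $f_0(\cdot,k)$ has no poles for any $k$. The coefficients of $f_0$ are therefore analytic, and Proposition \ref{mainP} shows that $E$ is an eigenvalue. \qed

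\subsection{Positivity of the Laplace sequence}

\begin{lemma}\label{Lpos}
Assume Hypothesis \ref{Hconf}. Let $B$ and $V$ be real analytic, let $x_0$ be a crossing point, and let $f$ be as in \eqref{poly} and \eqref{herg}. Then $U_0,\dots,U_{n-1}$ are analytic and positive near $x_0$, and $U_n\equiv0$.
\end{lemma}

\begin{proof}
We prove by induction on $j\leq n$ that $A_j$, $U_j$ and the coefficients of $f_j$ are analytic near $x_0$, and that at $x_0$
\begin{equation}\label{hergj}
-\frac{f_j'}{f_j}=\sum_{i=1}^{n-j}\frac{r_i}{k-k_i}
\end{equation}
for some $r_i>0$ and some distinct real $k_i$, depending on $j$. For $j=0$ this is \eqref{herg}.

Suppose that it holds for some $j<n$. Letting $k\to\infty$ in \eqref{hergj} gives $U_j(x_0)=2\sum_ir_i>0$. So $A_{j+1}$, $U_{j+1}$ and $f_{j+1}$ are analytic near $x_0$. The right hand side of \eqref{hergj} decreases between its poles and has exactly one zero $\tilde k_i$ between two consecutive poles. Hence at $x_0$
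$$
\frac{f_j}{f_{j+1}}=\frac{U_j}2\Big(-\frac{f_j'}{f_j}\Big)^{-1}=k+c-\sum_{i=1}^{n-j-1}\frac{\tilde r_i}{k-\tilde k_i}\,,\qquad\tilde r_i>0\,.
$$
By \eqref{step},
$$
-\frac{f_{j+1}'}{f_{j+1}}=2(k-A_{j+1})-2\frac{f_j}{f_{j+1}}\,.
$$
The left hand side vanishes at $k=\infty$, so it equals $\sum_i2\tilde r_i/(k-\tilde k_i)$. This completes the induction. At the last step $f_n=1$, so $U_n\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{TodaTh} and of the second part of Theorem \ref{elecTh}}

\paragraph{The chain.} Let $V=0$ and $E=(2n+1)b$. Then $U_{-1}=2E-U_0$. If $U_j=e^{u_j}$ for $0\leq j<n$, the recursion \eqref{Laplace} together with $U_n=0$ reads
$$
u''=-Ce^u+(2E,0,\dots,0)\,.
$$
One checks that $C\overline U=(2E,0,\dots,0)$, so this is \eqref{Toda}. The matrix $C$ is positive definite, since
$$
\xi\cdot C\xi=(C_{00}-1)\,\xi_0^2+\sum_{j=0}^{n-2}(\xi_j-\xi_{j+1})^2+\xi_{n-1}^2\,.
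$$
The system \eqref{Toda} conserves the energy
\begin{equation}\label{energy}
\mathcal E:=\tfrac12\,u'\cdot C^{-1}u'+\sum_{j=0}^{n-1}\big(e^{u_j}-\overline U_ju_j\big)\,.
\end{equation}
This is a strictly convex function of $(u,u')$ with compact sublevel sets, and its minimum is attained at the equilibrium. So all solutions are global, real analytic and bounded, with bounded derivative. Those which start near the equilibrium stay near it.

\paragraph{From the chain to a flat band.} Let $u$ solve \eqref{Toda}. We have $e^u-\overline U=-C^{-1}u''$ and $B_u-b=\overline U_0-e^{u_0}$. Hence $A(x)-bx$ is bounded, and $B_u$ is confining. The Laplace sequence of $(B_u,0,E)$ is $U_j=e^{u_j}$ for $0\leq j<n$, and $U_n=0$. By Theorem \ref{mainTh}, $E$ is an eigenvalue. This formula also shows that $B_u$ determines $u$. If $B_u$ is constant, then all $U_j$ are constant and $u$ is the equilibrium.

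To find the index of the flat band we count the zeros of $f_0(\cdot,k)$. By \eqref{step},
$$
f_j=(k-A_{j+1})f_{j+1}-\tfrac14U_{j+1}f_{j+2}\quad(0\leq j\leq n-2),\qquad f_{n-1}=k-A_n,\qquad f_n=1\,.
$$
Thus $f_0(x,\cdot)$ is the characteristic polynomial of the Jacobi matrix with diagonal entries $A_1,\dots,A_n$ and off-diagonal entries $\frac12U_1^{1/2},\dots,\frac12U_{n-1}^{1/2}$. Moreover $f_1/f_0$ is the first diagonal element of its resolvent, and so has positive residues. The roots $k_i(x)$ of $f_0$ are real and simple. They stay within a bounded distance of $A(x)$, because the $A_j-A$ and the $U_j$ are bounded. The identity
$$
\sum_{i=1}^n\frac{k_i'}{k-k_i}=-\frac{f_0'}{f_0}=\frac{U_0}2\,\frac{f_1}{f_0}
$$
shows that $k_i'>0$. Each $k_i$ is therefore an increasing bijection of $\R$. So the eigenfunction $e^{kx-W}f_0(x,k)$ has exactly $n$ zeros for every real $k$, and $\lambda_n\equiv E$.

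\paragraph{From a flat band to the chain.} Under the assumptions of the second part of Theorem \ref{TodaTh}, the field is confining and real analytic by Theorem \ref{mainTh}, and it has a crossing point $x_0$. Let $n$ be the degree of the polynomial in Proposition \ref{mainP}. Since $B$ is not constant, $n\geq1$. Put $b:=E/(2n+1)>0$. By Lemma \ref{Lpos}, the functions $\log U_j$, $0\leq j<n$, solve \eqref{Toda} near $x_0$. This solution extends to a real analytic solution $u$ on $\R$. The analytic functions $B$ and $B_u$ agree near $x_0$, hence everywhere. This proves Theorem \ref{TodaTh}.

\paragraph{The electric case.} If $B\equiv b>0$, every point is a crossing point. Now $U_0=E-b-V$ and $U_{-1}=U_0+2b$. The recursion becomes $u''=-Ce^u+(2b,0,\dots,0)$ with $C_{00}=1$. This matrix is still positive definite, and $C\overline U=(2b,0,\dots,0)$. The three preceding paragraphs apply without other change, with the first part of Theorem \ref{elecTh} in place of Theorem \ref{mainTh}. Since $e^{u_0}$ has mean value $2nb$, the mean value of $V$ is $E-(2n+1)b$. \qed

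\subsection{Proof of Corollary \ref{cor}}

The first point follows from Theorem \ref{mainTh}. In the other points, Theorem \ref{TodaTh} shows that an eigenvalue can only occur for a field $B_u$ with $n\geq1$ and $u$ different from the equilibrium. The flat band then has index $n$, so it is never the lowest one.

Such a field is bounded, and so is $A(x)-bx$. Suppose that it has a limit at $+\infty$ or at $-\infty$. By compactness, some translates of $u$ converge to a solution whose first component is constant. That solution is the equilibrium. The conserved energy \eqref{energy} of $u$ is then minimal, so $u$ itself is the equilibrium, which is excluded. This proves the second point.

Fix $n\geq1$ and suppose that the $n$-th band of $H_{gB}$ is flat for some $g>0$. Then $B$ is real analytic and has a mean value $\overline B$. For \emph{every} such $g$, the eigenvalue equals $ge$ with $e:=(2n+1)\overline B$. Put $\eta:=1/g$ and write the Laplace sequence of $(gB,0,ge)$ as $U_j=gZ_j$. Then
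$$
Z_{-1}=e+B,\qquad Z_0=e-B,\qquad Z_{j+1}=2Z_j-Z_{j-1}+\eta\,(Z_j'/Z_j)'\,.
$$
For $\eta=0$ this gives $Z_j=e-(2j+1)B$. As $B$ is continuous and not constant, there is a point $x_*$ where these numbers are non-zero for $0\leq j\leq n$. By induction, each $Z_j$ with $0\leq j\leq n$ is a quotient of two polynomials in $\eta$, with coefficients analytic near $x_*$, neither of which vanishes at $(x,\eta)=(x_*,0)$. Hence $Z_n(x_*)\neq0$ for all but finitely many $\eta$. A flat $n$-th band requires $Z_n\equiv0$, so the third point follows. The fourth is a consequence of the third and of Proposition \ref{Pfinite}. \qed

\subsection{A flat lowest band: proof of Theorem \ref{groundTh}}

Without a crossing point, the roots of $f$ need not be real. We look for a solution of \eqref{eqf}, with $V=0$, of the form
$$
f=(k-\zeta)(k-\overline\zeta)\,,\qquad\zeta=s+it,\quad t>0\,.
$$
If $B=E-4s'$, the left hand side of \eqref{eqf} is a real polynomial of degree at most one in $k$. It vanishes identically as soon as it vanishes at $k=\zeta$, and this is the case if
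\begin{equation}\label{zeta}
\frac{\zeta''}{\zeta'}=-\frac{i\,\overline\zeta{}'}t-2(\zeta-A)\,.
\end{equation}
Write $\zeta'=(w/t)e^{-i\vartheta}$ with $w>0$, and $v:=s-A$. Then \eqref{zeta} and $A'=E-4s'$ are equivalent to
\begin{equation}\label{sys}
t'=-\frac wt\sin\vartheta,\qquad\vartheta'=2t+\frac w{t^2}\cos\vartheta,\qquad w'=-2vw,\qquad v'=5s'-E,
\end{equation}
where $s'=(w/t)\cos\vartheta$.

We take the initial data $\vartheta=v=s=0$, $t=1$, $w=\delta$ at $x=0$, with $\delta$ and $E$ small. Then $\vartheta'$ is close to $2$, and we use $\vartheta\in[-\pi,\pi]$ as the independent variable. The resulting equations for $(t,w,v)$ are $2\pi$-periodic in $\vartheta$ and invariant under $(\vartheta,v)\mapsto(-\vartheta,-v)$. So $t$ and $w$ are even, $v$ is odd, and the solution is periodic if $v(\pi)=0$.

The number $v(\pi)$ is a smooth function of $(\delta,E)$ near the origin, and
$$
v(\pi)=-\tfrac\pi2E+\mathcal O(\delta^2+E^2)\,.
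$$
The implicit function theorem gives $E=E(\delta)=\mathcal O(\delta^2)$ such that $v(\pi)=0$. For this value of $E$ we find successively from \eqref{sys}, up to errors $\mathcal O(\delta^2)$,
$$
t=1+\tfrac\delta2(\cos\vartheta-1)\,,\qquad v=\tfrac{5\delta}2\sin\vartheta\,,\qquad\frac w\delta=1+\tfrac{5\delta}2(\cos\vartheta-1)\,.
$$
Consequently
$$
\frac{ds}{d\vartheta}=\frac{w\cos\vartheta}{2t^2+(w/t)\cos\vartheta}=\frac\delta2\cos\vartheta\,\Big(1+\delta\cos\vartheta-\frac{3\delta}2\Big)+\mathcal O(\delta^3)\,.
$$
Integrating over $[0,\pi]$, we get $0=v(\pi)=\frac{5\pi}4\delta^2-\frac\pi2E+\mathcal O(\delta^3)$. Thus
$$
E=\tfrac52\delta^2+\mathcal O(\delta^3)>0
$$
for small $\delta>0$.

The field $B=E-4s'=-4\delta\cos\vartheta+\mathcal O(\delta^2)$ is real analytic and periodic in $x$, and it changes sign. Since $v$ is periodic, $s'$ has mean value $E/5$. So $B$ has mean value $b=E/5>0$, and Hypothesis \ref{Hconf} holds. By Subsection \ref{SSconv}, $|k-\zeta(x)|^2e^{kx-W(x)}$ is an eigenfunction of $h(k)$ for every real $k$. It has no zeros, so $\lambda_0\equiv E=5b$. \qed

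\appendix
\section*{Appendices}

\section{Non-negative fields with finite flux on a half-line}\label{Afinite}

We use the following known fact, which combines Weidmann's theorem with subordinacy theory \cite{We,Gi,St}. Let $q$ be continuous and bounded from below on $\R$, and of bounded variation near $+\infty$ or $-\infty$, with limit $q_\infty$ there. Then the spectrum of $-d^2/dx^2+q$ in $L^2(\R)$ is purely absolutely continuous in $(q_\infty,\infty)$.

\begin{proposition}\label{Pfinite}
If $B\geq0$ and Hypothesis \ref{Hconf} fails, then $H_B$ has purely absolutely continuous spectrum.
\end{proposition}

\begin{proof}
The function $A$ is non-decreasing, with limits $A_\pm$ at $\pm\infty$. After a rotation of the plane by $\pi$, we may assume that $A_+<\infty$. The essential spectrum of $h(k)$ starts at $\theta(k):=\min_\pm(k-A_\pm)^2$. Above $\theta(k)$ the spectrum is purely absolutely continuous, by the fact just recalled. The eigenvalues below $\theta(k)$ are simple and lie on countably many analytic branches.

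Let $N\subset\R$ be a Borel set of measure zero. Its preimage under $\theta$, or under a non-constant analytic branch, has measure zero. If no branch is constant, it follows that $\mathbf 1_N(h(k))=0$ for almost every $k$, which proves the proposition.

Suppose that a branch equals a constant $E>0$ on some interval. The normalized real eigenfunctions then satisfy the Feynman--Hellmann identity
\begin{equation}\label{FH}
\int(k-A)\,\psi_k^2=0\,.
\end{equation}
Hence $A_-\leq k\leq A_+$. Since $E<\theta(k)$, the interval lies in $I:=(A_-+\sqrt E,\,k_*)$, where $k_*:=A_+-\sqrt E$. For $k\in I$ the operator $h(k)-E$ is Fredholm. By the analytic Fredholm theorem, $E$ is an eigenvalue and \eqref{FH} holds for all $k\in I$.

We let $k$ increase to $k_*$. There are $X>0$ and $c>0$ such that, for $k\leq k_*$ close to $k_*$,
$$
A-k\geq\tfrac12\sqrt E\ \text{ on }[X,\infty)\,,\qquad(k-A)^2-E\geq c^2\ \text{ on }(-\infty,-X]\,.
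$$
From \eqref{FH} and $\|(k-A)\psi_k\|^2\leq E$ we get
$$
\int_X^\infty\psi_k^2\leq2\,\|\psi_k\|_{L^2(-\infty,X)}\,.
$$
So $\|\psi_k\|_{L^2(-\infty,X)}$ is bounded away from zero. Moreover the $\psi_k$ are bounded in $H^1$, and $|\psi_k(x)|\leq|\psi_k(-X)|e^{c(x+X)}$ for $x\leq-X$. A subsequence therefore converges locally uniformly to a non-zero $\psi\in H^1(\R)$ which solves
$$
\psi''=-Q\psi\,,\qquad Q:=E-(A-k_*)^2\,.
$$
On $[X,\infty)$ the function $Q$ is non-negative and non-increasing.

If $\psi$ has finitely many zeros on this half-line, then $\psi$ or $-\psi$ is eventually positive and concave, and cannot tend to zero. Otherwise $Q>0$ there, and $\psi^2+\psi'^2/Q$ has the non-negative derivative $-Q'\psi'^2/Q^2$. The values of $\psi^2$ at successive critical points of $\psi$ then do not decrease, and again $\psi$ does not tend to zero. Both cases contradict $\psi\in H^1(\R)$.
\end{proof}

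\section{Solutions at large complex momentum}\label{AWKB}

\begin{lemma}\label{LWKB}
Let $K$ be a compact interval and fix $E$. There is $M>0$ such that the following holds for all $k\in\C$ with $|k|\geq M$. Given a solution $\psi$ of \eqref{ode}, define $\alpha$ and $\beta$ on $K$ by $\psi=\alpha+\beta$ and $\psi'=(k-A)(\alpha-\beta)$. For $x_1,x_2\in K$ put $S:=\int_{x_1}^{x_2}(k-A)$. Then
$$
\big|\alpha(x_2)-e^S\alpha(x_1)\big|+\big|\beta(x_2)-e^{-S}\beta(x_1)\big|\leq\frac M{|k|}\,e^{|\re k|\,|x_2-x_1|}\,\big(|\alpha(x_1)|+|\beta(x_1)|\big)\,.
$$
\end{lemma}

\begin{proof}
A direct computation gives
$$
\alpha'=(k-A)\alpha+r\,,\qquad\beta'=-(k-A)\beta-r\,,\qquad r:=\frac{B(\alpha-\beta)+(V-E)(\alpha+\beta)}{2(k-A)}\,.
$$
The diagonal part of this system has the propagator ${\rm diag}(e^S,e^{-S})$, whose norm is at most a constant times $e^{|\re k||x_2-x_1|}$. The remaining part has coefficients of size $\mathcal O(|k|^{-1})$ in $L^1(K)$. Duhamel's formula and Gronwall's inequality give the estimate.
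\end{proof}

\end{document}
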